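# Homoclinic tangencies and hyperbolicity for surface diffeomorphisms beyond the $C^1$ topology

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $0\le\beta<1$. We prove that every surface diffeomorphism whose derivative has modulus of continuity $o(|\log s|^{-\beta})$ can be approximated, in the norm associated with this modulus, by an Axiom A diffeomorphism or by one with a homoclinic tangency. The case $\beta=0$ is the theorem of Pujals and Sambarino.

## 1. Introduction

Newhouse [N] discovered that homoclinic tangencies prevent hyperbolicity from being $C^2$ dense on surfaces. Palis [P] proposed that they are the only obstruction.

CONJECTURE (Palis). *Let $M$ be a closed surface and $r\ge1$. The diffeomorphisms which satisfy Axiom A or have a homoclinic tangency are dense in $\mathrm{Diff}^r(M)$.*

Pujals and Sambarino [PS] proved the case $r=1$. The later global results are also in the $C^1$ topology: see Crovisier [Cr] and Crovisier–Pujals [CP1] for higher dimensions, and Moreira [Mo] for the disappearance of Newhouse's mechanism. In December 2026, F. Yang and J. Yang [YY] announced the $C^1$ conjecture in every dimension, with heterodimensional cycles allowed, and Shinohara [Sh] announced that Axiom A alone is $C^1$ dense on surfaces. We use neither announcement. These works rely on perturbations with a fixed small slope at uncontrolled scales, which need not be small for a prescribed modulus of continuity of the derivative. Near a given homoclinic orbit there are results in finer topologies, such as those of Gourmelon [G].

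We prove the global dichotomy in a scale of topologies strictly finer than $C^1$. Embed the closed surface $M$ in a Euclidean space, fix a finite atlas, and put
$$d_\beta(f,g)=\|f-g\|_{C^1}+\sup_{0<|x-y|\le1/e}\big|\log|x-y|\big|^{\beta}\,\|D(f-g)(x)-D(f-g)(y)\|,$$
with the supremum taken in the charts. Let $\mathcal D^\beta(M)$ be the space of diffeomorphisms whose derivative has modulus of continuity $o(|\log s|^{-\beta})$, with the distance $d_\beta$. It contains every diffeomorphism with Hölder derivative, and by mollification the smooth diffeomorphisms are dense in it. Also $\mathcal D^0(M)=\mathrm{Diff}^1(M)$.

THEOREM A. *Let $M$ be a closed surface and $0\le\beta<1$. Every $f\in\mathcal D^\beta(M)$ can be $d_\beta$-approximated by a $C^2$ diffeomorphism which either has a homoclinic tangency or satisfies Axiom A and the no-cycle condition.*

Here a homoclinic tangency is a nontransverse intersection of the stable and unstable manifolds of a periodic saddle. Axiom A together with the no-cycle condition is equivalent to hyperbolicity of the chain recurrent set $R(f)$ (see [FS]).

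COROLLARY. *For $\beta<1$, the diffeomorphisms which are Morse–Smale or have a transverse homoclinic point form an open and dense subset of $\mathcal D^\beta(M)$.*

Indeed, both conditions are $C^1$ open. A tangency becomes a transverse intersection after a $C^2$-small perturbation. If $R(f)$ is hyperbolic and infinite, there is a transverse homoclinic point. If it is hyperbolic and finite, nearby Kupka–Smale diffeomorphisms are Morse–Smale.

Let $R_0(f)$ be $R(f)$ with the hyperbolic sinks and sources removed. It is compact, because these orbits are isolated in $R(f)$. A compact invariant set has a *dominated splitting* if the tangent bundle over it splits into invariant lines $E\oplus F$ with $\|Df^n|_E\|\le C\lambda^n\|Df^n|_F\|$ for some $C>0$, $\lambda<1$ and all $n\ge0$. Theorem A will follow from the next result.

THEOREM B. *There is a dense set $\mathcal P\subset\mathrm{Diff}^2(M)$ with the following property. If $f\in\mathcal P$ and $R_0(f)$ has no dominated splitting, then, for every $\beta<1$, $f$ is a $d_\beta$-limit of $C^2$ diffeomorphisms with homoclinic tangencies.*

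In the $C^1$ topology one obtains tangencies by closing an orbit and changing the derivative along it with Franks' lemma [Fr]. For $d_\beta$, the permitted change depends on the distances between the points of the orbit. We therefore need a connecting lemma which produces well separated orbits. There is a second difficulty: the orbit produced may be a sink which is too strong to be turned into a saddle at that separation. We deal with this at a second, much coarser, scale.

The connecting lemma follows the scheme of Pugh [Pu], Hayashi [H] and Bonatti–Crovisier [BC], with exponential bounds at each step. These bounds use random perturbations in the spirit of Kaloshin–Hunt [KH], local symmetry breaking from distributed computing [AGLP], [L], and the isotropic position used by Forster [Fo]. Our critical times are finite versions of the critical points of [PRH] and [CP2]. Passing from a small angle to a tangency is an idea of [PS], and Lemma 3.2.3 quantifies an argument of Mañé [Ma]. Lemma 3.6.1 adapts Schwartz's distortion argument [Sc].

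We do not reach $\beta\ge1$, and in particular we do not prove the conjecture for any $r>1$. Spreading a perturbation over $N$ iterates gives slope $1/N$ at a scale exponentially small in $N$, so the method stops at $\beta=1$.

Section 2 deduces Theorem A from Theorem B, and Section 3 proves Theorem B.

## 2. Proof of Theorem A

We use the following result.

THEOREM 2.1 ([PS, Theorem B]). *Let $g$ be a $C^2$ surface diffeomorphism. A compact invariant set which has a dominated splitting, and whose periodic points are all hyperbolic saddles, is the union of a hyperbolic set and finitely many normally hyperbolic periodic circles on which the return map is conjugate to an irrational rotation.*

Since $\mathcal P$ is $d_\beta$-dense, we may take $f\in\mathcal P$. By Theorem B we may assume that $R_0(f)$ has a dominated splitting.

Choose a neighborhood $V$ of $R_0(f)$ such that, for $g$ close to $f$, every compact $g$-invariant subset of $V$ has a dominated splitting. Only finitely many sinks and sources of $f$ meet $M\setminus V$. The chain recurrent set is upper semicontinuous, so $R_0(g)\subset V$ for all $g$ close to $f$.

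As in [PS, §2], choose $g$ arbitrarily $C^2$-close to $f$, Kupka–Smale, and without normally hyperbolic circles carrying irrational rotations. By Theorem 2.1, $R_0(g)$ is hyperbolic of saddle type. Infinitely many sinks or sources would have to accumulate on this set, with whole orbits in arbitrarily small neighborhoods of it. This is impossible. Hence $R(g)$ is hyperbolic. □

## 3. Proof of Theorem B

Fix $\beta<1$ and $\alpha$ with $\max(\beta,1/2)<\alpha<1$. Let $\Lambda\ge10$ bound the first two derivatives of $f^{\pm1}$ in exponential charts. The letters $C,c$ denote positive constants depending only on $f,\alpha,\beta$.

Throughout, $T$ is a large integer and $o(1)$ refers to $T\to\infty$. Put
$$\varepsilon=T^{-\alpha},\qquad \rho=2^{-aT},\qquad \nu=\rho^{K},$$
where $a$ is an integer with $2^a\ge(2\Lambda)^{60}$, and $K=100\cdot20000^6$. Thus $\rho^{-1/2}$ bounds the first two derivatives of $f^k$ for $|k|\le10T$. We write $\varepsilon_S,\rho_S,\nu_S$ when $T$ is replaced by $S$. The choice of $\alpha$ ensures that $\varepsilon T^\beta\to0$, while $e^{\varepsilon T}$ exceeds every power of $T$.

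A sequence $(x_i)$ is a *$\delta$-pseudo-orbit* if its errors $e_i=\mathrm{dist}(f(x_{i-1}),x_i)$ are at most $\delta$. Its *cocycle* consists of the derivatives $A_i$ at $0$ of $\exp_{x_{i+1}}^{-1}\circ f\circ\exp_{x_i}$, written in orthonormal bases. Matrices at nearby points are compared by parallel transport. Put
$$A(s,t)=A_{t-1}\cdots A_s,\qquad A(t,s)=A(s,t)^{-1}\qquad(s\le t).$$
For a matrix $X$ let $\hat X=X/|\det X|^{1/2}$, so that $\|\hat X\|=\|\hat X^{-1}\|\ge1$.

A *loop* of period $n$ is an $n$-periodic pseudo-orbit with $x_0,\dots,x_{n-1}$ distinct. Its *return matrix* at time $t$ is $A(t,t+n)$. We denote by $r_i$ the distance from $x_i$ to the other points of the loop, truncated at a small fixed constant. The same terms apply to maps close to $f$.

Consider the set of almost periodic points
$$\mathcal N_T=\{x:\ \mathrm{dist}(x,f^qx)\le\nu\text{ for some }1\le q\le4T\}.$$

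LEMMA 3.0.1. *There is a dense set $\mathcal P\subset\mathrm{Diff}^2(M)$ such that, for $f\in\mathcal P$, a suitable $\Lambda$, and all large $T$, the following hold.*

1. *Every $x\in\mathcal N_T$ is $\rho^{10}$-close to a hyperbolic periodic point $p$ of period at most $4T$ whose orbit is $\nu$-separated. If $p$ is a sink or a source, every periodic $\nu$-pseudo-orbit through $x$ lies in the basin of its orbit.*
2. *For $\delta\le\nu$, every finite $\delta$-pseudo-orbit contained in $\mathcal N_T$ is $\delta/\nu$-shadowed by an orbit segment.*

MAIN LEMMA. *Let $f\in\mathcal P$, let $T$ be large, and let $x_*\in R(f)\setminus\mathcal N_T$. There is a loop of period $n>4T$ such that*
$$\mathrm{dist}(x_0,x_*)\le\rho^2\nu,\qquad r_i\ge e^{-CT},\qquad e_i\le\min(\rho^2\nu,\ C\varepsilon r_i).$$

Subsections 3.1 and 3.2 give criteria for tangencies. Lemma 3.0.1 is proved in 3.3, and the Main Lemma in 3.4 and 3.5. We conclude in 3.6 and 3.7.

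### 3.1. Perturbations along a loop

Consider a loop of a map $g$, with cocycle $(A_i)$, and another periodic cocycle $(A_i')$. Put
$$\eta_i=e_i/r_i+\|A'_{i-1}-A_{i-1}\|.$$
The *cost* of $(A_i')$ is $\eta=\max_i\eta_i|\log r_i|^\beta$.

LEMMA 3.1.1. *Let $g$ be $C^2$ and $d_\beta$-close to $f$, and let the cost $\eta$ be small. There is a $C^2$ diffeomorphism $g'$ for which the loop is a periodic orbit with cocycle $(A_i')$, and*
$$d_\beta(g',g)\le C\eta,\qquad \|g'-g\|_{C^1}\le C\max\eta_i,\qquad \|g'\|_{C^2}\le C\big(\|g\|_{C^2}+1/\min r_i\big).$$

*Proof.* In the chart at $x_i$, take the affine map sending $g(x_{i-1})$ to $x_i$ with linear part $A'_{i-1}A_{i-1}^{-1}$. Cut it off to the identity outside $B(x_i,r_i/3)$. Its difference from the identity has first derivative at most $C\eta_i$ and second derivative at most $C\eta_i/r_i$. The oscillation of the derivative at scale $s$ is therefore at most
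$$C\eta_i\min(1,s/r_i)\le C\eta_i|\log r_i|^\beta\,|\log s|^{-\beta}.\tag{1}$$
The supports are disjoint, so together these maps define a diffeomorphism $\psi$ with $d_\beta(\psi,\mathrm{id})\le C\eta$. Take $g'=\psi\circ g$. □

LEMMA 3.1.2. *Let $L$ be large. Let $g$ be $d_\beta$-close to $f$, with $\|g\|_{C^2}\le e^L$, and let it have a periodic orbit of period at most $L$ with all $r_i\ge e^{-L}$. Suppose that a return matrix $B$ has real eigenvalues $\lambda,\sigma$ and that one of the following holds:*

a) *$|\lambda|\le1-1/L$, $|\sigma|\ge1+1/L$, and the angle $\theta$ between the eigenlines is at most $L^{-3}$;*

b) *$|\lambda|=|\sigma|=1$.*

*Then there is a $C^2$ diffeomorphism with a homoclinic tangency at $d_\beta$-distance at most $C/L$ from $g$.*

*Proof.* In case b), first change the cocycle arbitrarily little so that $B$ has finite order. In both cases, replace $g$ by its linear part near each point of the orbit, using a cutoff at radius $e^{-3L}$. By (1) this changes $g$ by at most $CLe^{-2L}$. The return map now equals $B$ on a ball of radius $4b\ge e^{-CL}$, whose intermediate iterates avoid that ball.

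In case a), choose orthonormal coordinates in which the unstable line is $w=0$ and the stable line is $w=u\tan\theta$. Let $\chi$ be a standard bump function, equal to $1$ near $z=(b,0)$ and supported in $B(z,b/(10L))$. Put
$$\psi(u,w)=(u,\ w+\chi(u,w)\,u\tan\theta).$$
The strict past of $z$ and the strict future of $\psi(z)$ avoid the support of $\chi$. Hence $\psi(z)$ is a homoclinic tangency of $\psi\circ g$. By (1), the size of this perturbation is at most $C\theta L\cdot L^\beta\le C/L$.

In case b), there is a small periodic disc, with disjoint iterates during one period, whose return map is the identity. Compose with the time-$t$ map of a smooth vector field supported in this disc and having a saddle with a homoclinic loop. Let $t$ be small. □

### 3.2. Critical times

*Definition.* A time $t$ is *$T$-critical* for a cocycle if there are a unit vector $v$ and integers $-T\le k_-<0<k_+\le T$ such that, for both $k=k_\pm$,
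$$|\hat A(t,t+k)v|\le10,\qquad\text{and either }|k|=T\text{ or }\|\hat A(t,t+k)\|\ge T^{99}.$$
It is *strongly $T$-critical* if this holds with $2$ and $T^{100}$ in place of $10$ and $T^{99}$, and moreover $\|\hat A(t,t+k)\|\le\Lambda T^{100}$ for all $k_-\le k\le k_+$.

*Remark* 3.1. Multiplying matrices by scalars does not affect these notions. A strongly critical time remains critical if each matrix changes by at most $CT^{-400}$, because the normalized products involved then change by at most $CT\cdot T^{300}\cdot T^{-400}$.

LEMMA 3.2.1. *If $R_0(f)$ has no dominated splitting, it contains a point $x_*$ for whose orbit the time $0$ is strongly $T$-critical for all large $T$.*

*Proof.* It suffices to find $x_*$ and a unit vector $v$ with $|\hat A(0,k)v|\le1$ for all $k\in\mathbb Z$. One then stops, in each direction, when $|k|=T$ or when the norm first reaches $T^{100}$.

Suppose there is no such pair. By compactness there are $m$ and $b>1$ such that each vector is expanded by a factor $b$ by some normalized iterate of order at most $m$. Along any orbit in $R_0(f)$, choose $v_k=\hat A(0,k)v_0$ with $|v_0|=1\le|v_n|$. Starting at time $n$, apply this expansion repeatedly until the time leaves $[0,2n]$. This takes at least $n/m$ steps, so
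$$\|\hat A(0,2n)\|\ge\max(|v_0|,|v_{2n}|)\ge\Lambda^{-m}b^{n/m}.$$
Uniform exponential growth of the ratio of the singular values implies domination [BG, Theorem A]. This is a contradiction. □

We shall use an elementary fact. Given matrices $X,Y$ and a small $\vartheta>0$, there is a rotation $R$ of angle at most $\vartheta$ with
$$\|XRY\|\ge\tfrac12\vartheta\,\|X\|\,\|Y\|.\tag{2}$$
To find it, turn the most expanded image direction of $Y$ away from the most contracted direction of $X$.

LEMMA 3.2.2. *Let $g$ be $C^2$ with $d_\beta(g,f)=o(1)$. Consider a loop of $g$ of period $n>4T$, and let $T\le m\le n/4$. Suppose that:*

1. *some cocycle of cost $o(1)$ has $0$ as a $T$-critical time, and its return matrix $B$ at $0$ satisfies $\|B\|,\|B^{-1}\|\ge1/2$;*
2. *$r_i\ge e^{-CT}$ for $-T\le i\le T+m$;*
3. *$n$, $\log\|g\|_{C^2}$ and all $|\log r_i|$ are at most $e^{\varepsilon m/10}$.*

*Then $f$ is at $d_\beta$-distance $o(1)$ from a $C^2$ diffeomorphism with a homoclinic tangency.*

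*Proof.* We change the matrices between times $-T$ and $T+m$ by at most $C\varepsilon$. By 2, the cost remains $o(1)$. Inverting the cocycle if necessary, assume $|\det B|\le1$. Put $G=e^{\varepsilon m}$, and write $B=PXYQ$ by cutting at the times $k_+$, $k_++m$ and $n+k_-$.

We can *squeeze* a vector along a block of matrices. This means composing each matrix with the map which multiplies the current image of the vector by $e^{-\varepsilon}$ and its normal by $e^\varepsilon$. Determinants do not change.

If $\|\hat Q\|<T^{99}$, then $k_+=T$. In that case squeeze $v$ along $Q$, which gives $\|\hat Q\|\ge e^{\varepsilon T}/10$. Treat $P^{-1}$ in the same way. If $\|\hat Y\|<G$, squeeze its most contracted vector. No block norm has decreased, and now
$$\|\hat P\|,\|\hat Q\|\ge T^{99},\qquad |\hat P^{-1}v|,|\hat Qv|\le10,\qquad\|\hat Y\|\ge G.$$

Apply (2) at the three junctions. The new return matrix $B'$ satisfies
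$$\|\hat B'\|\ge c\varepsilon^3\|\hat P\|\|\hat X\|\|\hat Y\|\|\hat Q\|\ge c\varepsilon^3\max(G,\|\hat B\|).$$
It follows that $|\hat B'v|$ and $|\hat B'^{-1}v|$ are at most $\varepsilon^2\|\hat B'\|$. So, in the basis $(v,v^\perp)$, every entry of $B'$ except the upper right one is at most $\varepsilon^2\|B'\|$ in modulus.

If $|\det B|<1/G$, multiply the $m$ matrices of $Y$ by $e^{\varepsilon/2}$. In either case we then have $|\det B'|\le1$ and $\|B'\|\ge c\varepsilon^3G^{1/2}$.

As $R$ runs through the rotations of angle at most $\varepsilon$, the trace of $RB'$ covers $[-3,3]$. Choose $R$ so that the eigenvalues are $2$ and $\frac12\det B'$. The angle between the eigenlines is at most $C/\|B'\|\le G^{-1/3}$. Apply Lemma 3.1.1, and then Lemma 3.1.2 a) with $L=G^{1/9}$. □

LEMMA 3.2.3. *The same conclusion holds if $f$ has a $\nu$-separated saddle orbit of period $q\le4T$ with a $T$-critical time.*

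*Proof.* Changes of size $C\varepsilon$ in the cocycle have cost $o(1)$. We use Lemma 3.1.2 with $L=T^2$. In bases whose first vector is stable,
$$A_i=\begin{pmatrix}a_i&b_i\\0&d_i\end{pmatrix},\qquad\lambda=\prod a_i,\qquad\sigma=\prod d_i.$$
If $|\lambda/\sigma|\ge e^{-3\varepsilon q}$, rescale the diagonal entries to reach case b). Assume from now on that $|\lambda/\sigma|<e^{-3\varepsilon q}$.

The unstable line at time $j$ is spanned by $(\zeta_j,1)$, where
$$\zeta_j=\sum_{k\ge0}\frac{b_{j-k-1}}{d_{j-k-1}}\prod_{i=j-k}^{j-1}\frac{a_i}{d_i}.$$
Suppose that some product of $k$ consecutive ratios $|a_i/d_i|$ exceeds $T^8e^{-\varepsilon k}$. Multiply every $a_i$ by $e^\varepsilon$. Then multiply all matrices by a common scalar in $[e^{-2\varepsilon},e^\varepsilon]$, so that $|\lambda|\le e^{-\varepsilon q}$ and $|\sigma|\ge e^{\varepsilon q}$. The product now exceeds $T^8$, and by removing full periods we may assume $k<q$. Changing the corresponding entry $b_{j-k-1}$ by $\varepsilon$ changes $\zeta_j$ by at least $c\varepsilon T^8$. Either before or after this change we have $|\zeta_j|\ge T^7$, and case a) applies.

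It remains to exclude the possibility that all these products are at most $T^8e^{-\varepsilon k}$. In that case $|\zeta_j|\le T^9$, so the sines of the angles between the invariant lines are at least $T^{-10}$. Let the critical time be $0$, and let $e^s,e^u$ be unit eigenvectors. Then
$$T^{-10}\le|\hat A(0,k)e^s|\,|\hat A(0,k)e^u|\le T^{10}\qquad(k\in\mathbb Z),$$
and for $k\ge0$ both $|\hat A(0,k)e^s|$ and $|\hat A(0,-k)e^u|$ are at most $T^{14}e^{-\varepsilon k/2}$. Either alternative in the definition of criticality therefore gives
$$|\hat A(0,k_+)e^u|\ge T^{80},\qquad|\hat A(0,k_-)e^s|\ge T^{80}.$$
Since $|\hat A(0,k_\pm)v|\le10$, both coordinates of $v$ in the basis $(e^s,e^u)$ are at most $10T^{-70}$. This contradicts $|v|=1$. □

### 3.3. Proof of Lemma 3.0.1

LEMMA 3.3.1. *Every smooth diffeomorphism $f_0$ is a $C^2$-limit of diffeomorphisms $f$ with the following property for all small $s=2^{-k}$. Suppose that $(2\Lambda)^{30q}\le1/s$, that $x,\dots,f^{q-1}x$ are $s$-separated, and that $\mathrm{dist}(x,f^qx)\le s^{100}$. Then the eigenvalues of the return matrix $B$ of this loop are at distance at least $s^{100}$ from the unit circle.*

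*Proof.* For each dyadic $s\le s_0$ take a maximal $s/20$-separated set. For each of its points $y$, take a bump function equal to $1$ on $B(y,s/10)$ and supported in $B(y,s/5)$. Multiply it by $s^3$ and by an affine vector field in the chart at $y$. Choose all coefficients of these affine fields independently and uniformly in $[-1,1]$.

The sum $Z$ of all these fields has $C^2$ norm $O(s_0)$. Put $f(x)=f_0(\exp_xZ(x))$. One value of $\Lambda$ works for all such $f$.

Write $\gamma=s^{100}$, and fix a net in $M$ of mesh $\gamma s^3$. If the property fails at $s$, then for some $q$ there is a point $x$ of the net such that:

- $x,\dots,f^{q-1}x$ are $s/2$-separated;
- $\mathrm{dist}(x,f^qx)\le2\gamma$;
- one of $|\det(B-I)|$, $|\det(B+I)|$, $|\det B-1|$ is at most $C\gamma/s$.

Fix $x$ and $q$. Fix also one of the $Cs^{-2}$ bumps of scale $s$, and require its center to be within $s/20$ of $f^{q-1}x$. Condition on the coefficients of all the other bumps. The earlier iterates avoid the support of the chosen bump, so $f^{q-1}x$ and $Df^{q-1}(x)$ are determined. The $1$-jet of $f$ at $f^{q-1}x$ has conditional density at most $Cs^{-18}$.

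The permitted values of $f^qx$ have area at most $C\gamma^2$. The permitted matrices $B$, which have norm at most $1/s$, have volume at most $Cs^{-3}(\gamma/s)^{1/2}$. Passing from $B$ to its last factor multiplies volume by at most $Cs^{-4}$. Summing over the bumps, the probability for given $x,q$ is at most $Cs^{-30}\gamma^{5/2}$.

There are at most $C\gamma^{-2}s^{-7}$ pairs $(x,q)$. So the property fails at $s$ with probability at most $Cs^{13}$, and the Borel–Cantelli lemma applies. □

Let $\mathcal P$ be the set of these diffeomorphisms. We next remove the separation hypothesis, using the fact that a return matrix has only two eigenvalues.

LEMMA 3.3.2. *Let $f\in\mathcal P$ and $x\in\mathcal N_T$. There are $q\le4T$ and $\gamma\in[\nu^{1/100},\rho^{100}]$ such that the loop $x,\dots,f^{q-1}x$ is $\gamma$-separated, has error at most $\gamma^{100}$, and has eigenvalues at distance at least $\gamma$ from the unit circle.*

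*Proof.* Put $s_1=\rho^{100}$ and $s_{j+1}=s_j^{20000}$, so that $s_7=\nu$. Let $q_j$ be the least $q\ge1$ with $\mathrm{dist}(x,f^qx)\le s_j$. Then $q_1\le\dots\le q_7\le4T$.

If $q_j=q_{j+1}$ for some $j$, the corresponding loop is $s_j^2$-separated and has error at most $s_{j+1}$. Lemma 3.3.1 then gives the result with $\gamma=s_j^{200}$. We show that the remaining case, $q_1<\dots<q_7$, is impossible.

Suppose $x$ returns within $\delta$ at two times $k,l\le4T$. Then it returns within $\rho^{-1}\delta$ at time $\gcd(k,l)$. Indeed, one can go from $0$ to $\gcd(k,l)$ inside $[0,k+l)$ by fewer than $8T$ steps $+k$ or $-l$, and each step moves the iterate of $x$ by at most $\rho^{-1/2}\delta$.

Let $p_j=\gcd(q_j,\dots,q_7)$ and $u_j=\exp_x^{-1}(f^{p_j}x)$. Then $p_j$ divides $p_{j+1}$, and $|u_j|\le\rho^{-6}s_j$. For $j\le6$ we also have $|u_j|>s_{j+1}$, because $p_j<q_{j+1}$.

Let $B=Df^{p_1}(x)$ in the chart at $x$. For $kp_1\le4T$ we have $Df^{kp_1}(x)=B^k+O(\rho^{90})$. For $j=1,3,5$, summing successive displacements gives
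$$u_{j+2}=\Phi_j(B)u_j+O(\rho^{80}|u_j|),\qquad \Phi_j(z)=\sum_{0\le i<p_{j+2}/p_j}z^{ip_j/p_1}.$$
Since $|u_{j+2}|\le\rho^{80}|u_j|$, we get $|\det\Phi_j(B)|\le\rho^{70}$. So some eigenvalue $z_j$ of $B$ has $|\Phi_j(z_j)|\le\rho^{35}$, and consequently
$$|z_j^{p_{j+2}/p_1}-1|\le\rho^{30}.$$
For $j'\ge j+2$, every term of $\Phi_{j'}(z_j)$ is then within $1/2$ of $1$, so $z_{j'}\ne z_j$. This gives three distinct eigenvalues $z_1,z_3,z_5$, a contradiction. □

We now prove Lemma 3.0.1. Take $x,q,\gamma$ as above, and let $B$ be the return matrix. On the annulus $||z|-1|\le\gamma/4$ the resolvent $(z-B)^{-1}$ has norm at most $C\rho^{-1}\gamma^{-2}$. The norms of its Laurent coefficients therefore have sum at most $C\rho^{-1}\gamma^{-3}$. It follows that the operator
$$(u_i)\longmapsto(u_{i+1}-A_iu_i)$$
on bounded sequences has an inverse of norm at most $\gamma^{-4}$. The contraction principle gives a periodic orbit of period $q$ within $\gamma^{95}$ of the loop. Let $p$ be its point near $x$. Its eigenvalues are at distance at least $\gamma/2$ from the unit circle, and the same operator bound holds along it.

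If $p$ is a sink, the inverse operator involves only past times. The bound then shows that a forward $\nu$-pseudo-orbit from $x$ stays within $\gamma^{80}$ of the orbit of $p$, and that this neighborhood lies in the basin. Sources are symmetric. This proves 1.

Let $y$ be at distance $t\in[\gamma^{21},\gamma^{20}]$ from the orbit of $p$, and let $1\le k\le4T$. If $q$ does not divide $k$, then $\mathrm{dist}(y,f^ky)\ge\gamma/2$. If it does, linearization gives $\mathrm{dist}(y,f^ky)\ge\gamma^3t-\rho^{-1}t^2>\nu$. Hence $y\notin\mathcal N_T$.

A $\delta$-pseudo-orbit in $\mathcal N_T$ starting at $x$ therefore stays within $\gamma^{21}$ of the orbit of $p$. There the nonlinear terms of the shadowing equation have Lipschitz constant at most $C\gamma^{21}$. Extend these terms and the errors by zero outside the given segment. The contraction principle gives a solution of size at most $C\gamma^{-4}\delta\le\delta/\nu$. This proves 2. □

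### 3.4. A tower with exponential bounds

Put
$$N=\lfloor1/\varepsilon\rfloor,\qquad s=\rho^4\nu,\qquad\mu=\rho s^5.$$
A point is *$t$-deep* in an open set $U$ if the ball of radius $t$ around it lies in $U$.

LEMMA 3.4.1. *There is a finite disjoint union $U$ of open sets $U_w$, each of diameter at most $4s$, such that $U,f(U),\dots,f^N(U)$ are disjoint and every $x\notin\mathcal N_T$ has a $\mu$-deep iterate $f^kx$ with $1\le k\le T$.*

*Proof.* We first describe a marking rule. Consider a sequence of positive integer labels $\ell_t\le e^{CT}$, $t\in\mathbb Z$. Call it *proper* if labels at distinct times at most $N$ apart are different.

For a proper sequence, let $p_t$ be the least prime not dividing $\prod_{0<|t'-t|\le N}(\ell_t-\ell_{t'})$. This product has at most $CT^2$ prime factors, so $p_t\le T^3$. The new labels $(p_t,\ \ell_t\bmod p_t)$ are proper and can be written with $b=O(\log T)$ bits.

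Start with all times marked. In round $i=1,\dots,b$, unmark each time whose $i$-th bit is $1$ and which is within $N$ of a marked time whose $i$-th bit is $0$. Two surviving times at most $N$ apart would agree in all bits. Thus the final marks are more than $N$ apart. Every time is within $Nb$ of a final mark. Whether $t$ is marked depends only on the labels within $R=N(b+1)=o(T)$ of $t$.

Now take a maximal $s/2$-separated set $\{y_j\}$ in $M$, and independent radii $R_j$ uniform in $[s,2s]$. Label a point by the least $j$ such that it lies in $B(y_j,R_j)$. The label is locally constant off the union $\Gamma$ of the boundary circles.

For $x\notin\mathcal N_T$, the points $x,\dots,f^Tx$ are more than $100s$ apart. We claim that the radii can be chosen so that, for every such $x$, at most two of these points are within $s^5$ of $\Gamma$. It is enough to check this, with $2s^5$, for the points of a $\mu$-net whose first $T$ iterates are $50s$-separated. Different times involve different radii, so the probability of failure is at most
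$$C\mu^{-2}T^3(Cs^4)^3<1.$$

For each proper word $w$ on $[-R,R]$ whose center is marked, let $U_w$ be the set of points whose iterates at these times avoid $\Gamma$ and have labels $w$. Since marks are more than $N$ apart, $U,\dots,f^N(U)$ are disjoint.

If $x\notin\mathcal N_T$, its orbit stays $s^5$-far from $\Gamma$ during a subinterval of $[0,T]$ of length at least $T/4$. This interval contains a mark $k\ge1$ together with $[k-R,k+R]$. The point $f^kx$ is $\mu$-deep. □

COROLLARY 3.1. *Let $\delta\le\mu^3$. A $\delta$-pseudo-orbit $y_0,\dots,y_m$ with none of $y_1,\dots,y_{m-1}$ being $\mu/2$-deep is $\delta/\mu$-shadowed by an orbit segment.*

*Proof.* By the lemma, $y_t\in\mathcal N_T$ whenever $t+T<m$. Shadow this initial part by Lemma 3.0.1, and continue the shadowing orbit for the remaining $T+1$ steps at most. If the initial part is empty, use the orbit of $y_0$. □

### 3.5. Proof of the Main Lemma

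*Step 1: a separated loop which jumps only deep inside $U$.* Put $\delta=\mu^{10}$. Partition $M$ into at most $C\delta^{-2}$ sets of diameter at most $\delta/(4\Lambda)$. Follow a $\delta/2$-pseudo-orbit from $x_*$ to $x_*$, passing from each point directly to the successor of the last visit to its set. This gives a periodic $\delta$-pseudo-orbit through $x_0=x_*$, of period at most $C\delta^{-2}$.

Cut it at its $\mu/2$-deep points, which exist because $x_*\notin\mathcal N_T$. Replace each piece by the orbit segment given by Corollary 3.1. Nonzero errors, which we call *jumps*, now occur only at the cuts.

If $\mathrm{dist}(x_i,x_j)\le\delta^4$ for some $0\le i<j<n$, delete $x_{i+1},\dots,x_j$. This adds an error of at most $\Lambda\delta^4$. Cut at all previous jumps and all $\mu/2$-deep points. If the new error is not at a cut, remove it by applying Corollary 3.1 to its piece. Points and jumps change by at most $C\delta^4/\mu$.

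Repeat this operation as long as possible. It can be done at most $C\delta^{-2}$ times, so the total change is much less than $\mu^9$. We obtain a $\delta^4$-separated loop with $\mathrm{dist}(x_0,x_*)\le2\mu^9$. Its jumps have size at most $\mu^8$ and arrive at $\mu/3$-deep points.

Call a visit $x_i\in U$ a *passage*, with *entry* $f(x_{i-1})$ and *exit* $x_i$. Both lie in the same $U_w$. The passages cut the loop into orbit segments with more than $N$ points each. For $0\le k\le N$, the points of the loop in $f^k(U_w)$ are exactly the $k$-th iterates of the exits in $U_w$.

To *splice* two passages is to exchange their exits, which splits the loop in two, and to keep the part containing the segment through $x_0$.

*Step 2: coordinates on $U_w$.* Fix $o\in U_w$, and let $D_k=Df^k(o)$. Choose $X\in SL(2,\mathbb R)$ minimizing the proper function
$$\sum_{k=1}^N\log\operatorname{tr}(Y_kY_k^{\mathsf T}),\qquad Y_k=XD_k^{-1}.$$
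Comparison with $X=I$ gives $\|X^{\pm1}\|\le2\rho^{-1}$. Define the positive matrices
$$\pi_k=\frac2N\,\frac{Y_kY_k^{\mathsf T}}{\operatorname{tr}(Y_kY_k^{\mathsf T})}\qquad(1\le k\le N),$$
and put $\omega_k=1/\|Y_k\|\ge\rho^2$ for $0\le k\le N$. At the minimum, $\sum\pi_k$ is orthogonal to all traceless matrices. Hence
$$\sum_k\pi_k=I,\qquad\|\pi_k\|\le2/N,\qquad\|Y_k^{-1}\pi_k\|\le2\omega_k/N.\tag{3}$$

Identify $U_w$ with a subset of $\mathbb R^2$ through $X\circ\exp_o^{-1}$. Since its diameter in $M$ is at most $4s$, for $z,z'\in U_w$ and $0\le k\le N$ we have
$$\tfrac12|Y_k^{-1}(z-z')|\le\mathrm{dist}(f^kz,f^kz')\le2|Y_k^{-1}(z-z')|.\tag{4}$$

Let $\sigma(z)=10^{-3}\,\mathrm{dist}(z,\mathbb R^2\setminus U_w)$. Partition $U_w$ into Whitney squares whose diameters lie between $\sigma/10$ and $\sigma/2$ at each of their points. A disc $B(z,100\sigma(z))$ meets at most $m_0$ squares, where $m_0$ is an absolute constant. Splice passages whose exits lie in the same square, until every square of every $U_w$ contains at most one exit.

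*Step 3: spreading the jumps.* A *plan* for a passage is a sequence $z_0,\dots,z_N$ from its entry to its exit, together with vectors $v_k$ such that $z_k-z_{k-1}=\pi_kv_k$. Initially take every $v_k$ equal to the exit minus the entry. Then $|v_k|\le\sigma(z_k)$.

Put $c_0=1/(20m_0)$. Suppose two plans in $U_w$ satisfy $|z_k-z_k'|\le c_0\sigma(z_k)$ for some $0\le k\le N$. Splice the two passages, naming them so that the entry $z_0$ and the exit $z_N'$ are kept. With $u=z_k'-z_k$ and $P_l=\pi_1+\dots+\pi_l$, give the new passage the plan
$$z_l+P_lu\quad(l\le k),\qquad z_l'-(I-P_l)u\quad(l>k).$$
Its vectors are $v_l+u$ and $v_l'+u$ respectively. Since $0\le P_l\le I$, each surviving point and vector changes by at most $|u|$. Repeat as long as possible. The process ends because the number of passages decreases.

We claim that $|v_k|\le2\sigma(z_k)$ throughout. As long as this holds, every plan has diameter at most $5\sigma$, by (3). Follow one pair $(z_k,v_k)$, and let $\sigma_0$ be the initial value of $\sigma(z_k)$. Each splice that changes this pair changes it by at most $2c_0\sigma_0$. Each such splice also permanently discards an exit within $12\sigma_0$ of the initial position of $z_k$. There are at most $m_0$ such exits. The total change is thus at most $\sigma_0/10$, which proves the claim by induction.

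Finally, replace the first $N+1$ points of each segment by the points $f^k(z_k)$ of its plan. All errors now occur at these points. By (3) and (4), the error at $f^k(z_k)$ is at most $8\omega_k\sigma(z_k)/N$.

On the other hand, the image under $f^k$ of the disc $B(z_k,c_0\sigma(z_k))\subset U_w$ contains no other point of the loop. So at $f^k(z_k)$ we have $r_i\ge\frac12c_0\omega_k\sigma(z_k)$. This gives $e_i\le C\varepsilon r_i$.

A nonconstant plan comes from a deep jump or from a splice of two passages with $\delta^4$-separated exits. In either case $\sigma\ge e^{-CT}$ along it. All other points belong to the $\delta^4$-separated loop of Step 1. Hence $r_i\ge e^{-CT}$ for all $i$.

The errors, and the distance from $x_0$ to $x_*$, are at most $C\rho^{-1}s\le\rho^2\nu$. If $n\le4T$, these bounds would give $x_*\in\mathcal N_T$. Thus $n>4T$. □

### 3.6. Contracting loops

Let $(x_i)$ be the loop given by the Main Lemma for a point $x_*\in R_0(f)\setminus\mathcal N_T$. Introduce the coarser scale
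$$S=\lfloor T^{(1-\alpha)/2000}\rfloor,\qquad\kappa=S^{-200}.$$
Put $W(n)=1$, and for $0\le t<n$ let
$$W(t)=\max_{t=t_0<\dots<t_k=n}\ \kappa^{k-1}\prod_{j=1}^k\|A(t_{j-1},t_j)\|.$$
By (2), this is an expansion which can be achieved by inserting small rotations at the interior points of the partition. We call those points *cuts*.

LEMMA 3.6.1. *$W(0)>e^{-\varepsilon n}$.*

*Proof.* Suppose not. We show that $x_*$ lies in the basin of a sink, which is impossible for a point of $R_0(f)$.

For $0\le t<n$ define $a_t=W(t)/W(t+1)\in[\Lambda^{-1},\Lambda]$ and
$$|u|_t=\frac1{W(t)}\max\Big\{|A(t,n)u|,\ \kappa\max_{t\le t'<n}W(t')\,|A(t,t')u|\Big\}.$$
Extend both periodically. Then
$$\kappa|u|\le|u|_t\le|u|,\qquad|A_tu|_{t+1}\le a_t|u|_t,\qquad\prod_{t=0}^{n-1}a_t\le e^{-\varepsilon n}.$$
For this proof, shift the origin of time so that $H_t=\sum_{0\le i<t}\log a_i\le-\varepsilon t$ for all $t\ge0$. Let $m$ be the first time with $H_m+\varepsilon m/2\le-T$. Then $m\le2T/\varepsilon+1$, and for $0\le t\le m$,
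$$-2T-C\le H_t\le0,\qquad H_m-H_t\le-\varepsilon(m-t)/2.\tag{5}$$

With a small constant $c_1$, put
$$Z_t=\sum_{i=t}^me^{H_i},\qquad\xi_t=e^{H_t}/Z_t,\qquad\tau_t=c_1\kappa^2\xi_t\ge e^{-3T}.$$
Write a nearby $\nu$-pseudo-orbit as $\exp_{x_i}u_i$. It satisfies
$$|u_{i+1}|_{i+1}\le a_i|u_i|_i\,(1+C\kappa^{-2}|u_i|_i)+C\nu.$$
By induction, $|u_t|_t\le\tau_t$ implies
$$|u_i|_i\le2e^{H_i-H_t}|u_t|_t+e^{-10T}\qquad(t\le i\le m),\tag{6}$$
because the sum of the terms $C\kappa^{-2}|u_i|_i$ is then at most $Cc_1$. For the same reason, $\|Df^{i-t}\|\le C\kappa^{-1}e^{H_i-H_t}$ on the set $\{|u|_t\le\tau_t\}$.

Let $m_1$ be the last time before $m$ with $H_{m_1}\ge-T/2$. Then
$$\sum_{t\le m_1}\xi_t\ge c\log(Z_0/Z_{m_1+1})\ge cT.$$
The terms smaller than $1/m$ contribute at most $1$. So there are a number $\xi$ and a set $J$ of times $t\le m_1$ such that $\xi_t\in(\xi,2\xi]$ on $J$ and $\xi\,\#J\ge cT/\log T$. Since $\#J\le m$,
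$$\sum_{t\in J}(\kappa\tau_t)^2\ge c\,\kappa^6\,\varepsilon T/\log^2T\longrightarrow\infty.$$
The area of $M$ is finite, so there are times $t<t+q$ in $J$ with $\mathrm{dist}(x_t,x_{t+q})\le\kappa\tau_t/100$. By (6),
$$\mathrm{dist}(x_i,x_{i+q})\le\frac{c_1\kappa^2e^{H_i}}{40Z_t}\le\frac{\tau_i}{40}\qquad(t\le i\le m).\tag{7}$$

Let $Q$ be the least multiple of $q$ which is at least $\varepsilon^{-1}\log^2T$. We claim that
$$\mathrm{dist}(x_{m-Q},x_m)\le\tau_{m-Q}/40.$$
If $Q=q$, this is (7). Otherwise $Q=o(T)$, so $H_i\le-T+o(T)$ on $[m-Q,m]$, and in particular $m-Q>t$. Since $Z_t\ge e^{-T/2}$, summing (7) bounds the distance by $e^{-T/3}$. As $\tau_{m-Q}=e^{-o(T)}$, the claim follows.

Let $D=\{|u|_{m-Q}\le\tau_{m-Q}\}$. By (5), (6) and the claim, every $\nu$-pseudo-orbit starting in $D$ is back in $D$ after $Q$ steps. Moreover $\|Df^Q\|\le C\kappa^{-1}e^{-\varepsilon Q/2}<1/2$ on $D$. So $D$ lies in the basin of a sink.

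Consider the $\nu$-pseudo-orbit which follows the loop from $x_{m-Q}$ until it comes near $x_*$, and then follows the orbit of $x_*$. It returns to $D$ every $Q$ steps. Hence $x_*$ lies in that basin. □

LEMMA 3.6.2. *Let $t_-<t<t_+$ be consecutive points of a partition realizing $W(0)$. Then $t$ is strongly $S$-critical, with $t_-\le t+k_-$ and $t+k_+\le t_+$.*

*Proof.* Put $X=\hat A(t_-,t)$ and $Y=\hat A(t,t_+)$. Removing the cut does not increase the value of the partition, so $\|YX\|\le\kappa\|X\|\|Y\|$. Since $\|YX\|$ is at least $\|X\|/\|Y\|$ and at least $\|Y\|/\|X\|$, both $\|X\|$ and $\|Y\|$ are at least $S^{100}$.

Let $v$ and $w$ be unit vectors most contracted by $Y$ and $X^{-1}$ respectively. The same inequality gives $\sin\angle(v,w)\le\kappa$.

Let $Z=\hat A(t,t')$ with $t_-\le t'\le t_+$. Moving the cut to $t'$ does not increase the value either, so
$$\|X\|\|Y\|\ge\|ZX\|\,\|YZ^{-1}\|\ge\|X\|\,|Zw|\cdot\|Y\|\,|Zv|.$$
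Thus $|Zv|\,|Zw|\le1$. As long as $\|Z\|\le\Lambda S^{100}$, these two lengths differ by at most $1$, so $|Zv|\le2$. In each direction, stop when $|t'-t|=S$ or when $\|Z\|$ first reaches $S^{100}$. □

### 3.7. End of the proof of Theorem B

Suppose that $f\in\mathcal P$, that $R_0(f)$ has no dominated splitting, and that $f$ is at positive $d_\beta$-distance from the $C^2$ diffeomorphisms with tangencies. For large $T$, the hypotheses of Lemmas 3.2.2 and 3.2.3 then cannot hold, either at scale $T$ or at scale $S$.

Take $x_*$ from Lemma 3.2.1. If $x_*\in\mathcal N_T$, Lemma 3.0.1 gives a nearby periodic point. It is a saddle, because $x_*\in R_0(f)$, and it has a $T$-critical time by Remark 3.1. This is excluded by Lemma 3.2.3.

So the Main Lemma gives a loop $(x_i)$, for which $0$ is $T$-critical. Every change of size $C\varepsilon$ in its cocycle has cost $o(1)$. By Lemma 3.1.1, the loop is a periodic orbit, with the same cocycle, of a diffeomorphism $h$ satisfying
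$$d_\beta(h,f)=o(1),\qquad\|h-f\|_{C^1}\le C\varepsilon,\qquad\|h\|_{C^2}\le e^{CT}.$$

Assume $|\det A(0,n)|\le1$. The other case is the same with time reversed, with sources replacing sinks in Lemma 3.6.1. The inverse of each return matrix now has norm at least $1$, so continuity gives the following.

$(*)$ *If a path of cocycles starts at $(A_i)$ and ends at one whose return matrix at time $t$ has norm at least $1$, then somewhere on the path this return matrix and its inverse both have norm at least $1$.*

*Claim 1: $n\le T^{10}$.*

Suppose $n>T^{10}$. Choose $C_0$ so that $Dh$ is within $C_0\varepsilon$ of $A_i$ on $B(x_i,\varepsilon)$. Let $\Omega(t,t')$ be the largest norm of $A'(t,t')$ over all choices of matrices with $\|A_i'-A_i\|\le C_0\varepsilon$. Varying the matrix just before time $t'$ shows that
$$\Omega(t,n)\ge c\varepsilon\,\Omega(t,t')\,\Omega(t',n)\qquad(t<t'\le n).$$

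Suppose first that $\Omega(0,n)\le e^{-\varepsilon n}$. For $1\le j\le\varepsilon n/(3|\log\varepsilon|)$, let $t_j$ be the last time with $\Omega(t_j,n)\le\varepsilon^{3j}$. Then
$$\Omega(t_j,t')\le C/\varepsilon\quad(t_j\le t'\le n),\qquad\Omega(t_j,t_i)\le C\varepsilon^2\quad(i<j).$$
There are many more than $\varepsilon^{-6}$ of these times. So $\mathrm{dist}(x_{t_j},x_{t_i})\le\varepsilon^3/2$ for some $i<j$. Up to time $t_i$, the iterates of $B(x_{t_j},\varepsilon^3)$ stay within $C\varepsilon^2$ of the loop. Therefore $h^{t_i-t_j}$ is a contraction of this ball into itself. But the ball contains two distinct periodic points, which is impossible.

Hence some permitted product has norm greater than $e^{-\varepsilon n}$. Restore the original matrices in the first and last $T$ places, which loses a factor of at most $e^{CT}\le e^{\varepsilon n}$. Then multiply all matrices by $e^{2\varepsilon}$. The return matrix at $0$ now has norm at least $1$, and $0$ remains critical along the straight path from $(A_i)$. By $(*)$, Lemma 3.2.2 applies with $g=f$ and $m=\lfloor n/4\rfloor$. This contradiction proves the claim.

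*Claim 2: if $0<t<n$ is strongly $S$-critical, then $r_t\ge\nu_S^3$.*

Suppose not. Put $R_j=S^{2j}\nu_S^3$ and $B_j=B(x_t,R_j)$, so that $B_0$ contains two points of the loop. Let $l_j$ be the least $l\ge1$ with $h^l(B_j)\cap B_j\ne\emptyset$.

Since $l_0\le n\le T^{10}$, there is $j=O(\log T)$ with $l_{j+1}>l_j/2$. For this $j$ we have $R_{j+1}\le\nu_S^2$. Put $l=l_j$. An $h$-orbit segment of length $l$ with both ends in $B_{j+1}$ has no intermediate point in $B_{j+1}$.

We first find a point $y$ such that
$$y,\ h^ly\in B(x_t,11R_j),\qquad\|Dh^l(y)\|\ge\tfrac12,\qquad\|Dh^l(y)^{-1}\|\ge\tfrac12.$$
Take $y_0\in B_j\cap h^{-l}(B_j)$. If it does not satisfy these conditions, suppose for instance that $\|Dh^l(y_0)\|<1/2$. In the other case, argue with $h^{-l}$ at $h^ly_0$. The inequality $\|Dh^l\|<1/2$ cannot hold on all of $B(y_0,10R_j)$, since $h^l$ would then contract into itself a ball containing two periodic points. So we may take for $y$ a point nearest to $y_0$ at which $\|Dh^l\|=1/2$.

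If $l\le4S$, then $x_t\in\mathcal N_S$. Replacing $x_0$ by $x_*$ gives a periodic $\nu_S$-pseudo-orbit through both $x_t$ and $x_*$. So the periodic point supplied by Lemma 3.0.1 is a saddle. It has an $S$-critical time, which is excluded by Lemma 3.2.3.

If $l>4S$, consider the loop $y,\dots,h^{l-1}y$ of $h$. Its only error is at $y$ and is at most $22R_j$, while its other points are at distance at least $S^2R_j/2$ from both $y$ and $h^ly$. Its own cocycle therefore has cost $o(1)$.

Iterating a close pair of its points until one of them reaches $y$ or $h^ly$ gives two separation bounds. The points at times $|i|\le2S$ are $e^{-CS}$-far from all others, and the whole loop is $\nu_S^3(2\Lambda)^{-l}$-separated. Time $0$ is $S$-critical by Remark 3.1, since $\varepsilon\le S^{-400}$. Finally, $e^{\varepsilon_SS/10}$ exceeds every power of $T$. So Lemma 3.2.2 applies at scale $S$, with $g=h$ and $m=S$. This contradiction proves the claim.

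*Conclusion.* Take a partition realizing $W(0)$. By Lemma 3.6.1, $W(0)>e^{-\varepsilon n}$.

If the partition has no cuts, multiplying all matrices by $e^\varepsilon$ gives a return matrix at $0$ of norm at least $1$. By $(*)$, Lemma 3.2.2 applies with $g=f$ and $m=\lfloor n/4\rfloor$, a contradiction.

Otherwise fix a cut $t$. By Lemma 3.6.2 and Claim 2, every cut is strongly $S$-critical and has $r_i\ge\nu_S^3$. Using (2), insert rotations of angle at most $2\kappa$ at the other cuts, and a rotation of angle at most $\varepsilon$ at time $0$. Then multiply all matrices by $e^{2\varepsilon}$. We can arrange that the return matrix at $t$ has norm at least
$$\tfrac12\varepsilon\,W(0)\,e^{2\varepsilon n}\ge\tfrac12\varepsilon\,e^{\varepsilon n}\ge1.$$

Join this cocycle to $(A_i)$ by shrinking the angles and the scalar. Along this path the cost is at most $C\varepsilon T^\beta+C\kappa S^\beta=o(1)$. The time $t$ remains $S$-critical, because its two windows lie between consecutive points of the partition. Also $r_{t+i}\ge\rho_S\nu_S^3$ for $|i|\le2S$, because $h$ permutes the loop.

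By $(*)$ and Claim 1, Lemma 3.2.2 applies at time $t$ and scale $S$, with $g=f$ and $m=S$. This last contradiction proves Theorem B. □
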